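\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
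\numberwithin{equation}{section}

\title[Rigidity and symmetry breaking for Ricci solitons]{On rigidity and symmetry breaking for steady and expanding Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Law's symmetry principle bounds the loss of symmetry between the asymptotic link of a steady or expanding gradient Ricci soliton and the soliton itself by the nullity of its stability operator. We ask whether the nullity is needed. For round cones it is not: in every dimension and for every cone angle, an expanding soliton asymptotic to the cone over a round sphere is Bryant's, with no assumption on curvature, stability, or topology.

In general it is needed, and the loss can be arbitrarily large. For every $n\geq4$ we construct a smooth expanding soliton whose link is a flat $(n-1)$-torus and whose isometry group is two-dimensional. For $n=8,12,16,\dots$ we construct asymptotically cylindrical steady solitons on orbifolds which lose $n-4$ dimensions of symmetry. Along the way, we prove that Appleton's solitons of large degree are strictly linearly stable in every even dimension.
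\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, a \emph{gradient Ricci soliton} (GRS) is a complete, connected Riemannian orbifold $(M^n,g)$, $n\geq3$, together with a smooth function $f$ such that
\begin{equation}\label{eq:GRS}
\Ric=\nabla^2f-\frac{\nu}{2}g,
\end{equation}
where $\nu=0$ (\emph{steady}) or $\nu=1$ (\emph{expanding}). Steady GRSs model slowly forming singularities of the Ricci flow, and expanding GRSs are the natural candidates for continuing a flow past a conical singularity. In both roles one knows the geometry at infinity and wishes to recover the interior. The first question is whether the symmetries at infinity extend.

We work in the setting of Law \cite{law}. \textbf{In particular, the orbifolds in our main theorems have singular sets of codimension at least four.} The asymptotic conditions are as follows.

\begin{definition}\label{def:acyl}
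Let $(\cS,\bar g_\infty)$ be a spherical space form of dimension $n-1$ and curvature $1$. Let $\Phi_t$ be the flow of $-\nabla f$ on a steady GRS. The soliton is \emph{asymptotically $\cS$-cylindrical} if, whenever $p_i\to\infty$ and $r_iR(p_i)\to\frac{n-1}{2}$, the flows $(M,r_i^{-1}\Phi_{r_it}^*g,p_i)$, $t\in[0,1)$, approach the shrinking cylinder $(\cS\times\R,\,(n-2)(2-2t)\bar g_\infty+dz^2)$ in the smooth pointed Cheeger--Gromov sense.
\end{definition}

\begin{definition}
Let $(\cS,\bar g_\infty)$ be a closed connected Riemannian manifold, and put $\bar g=dr^2+r^2\bar g_\infty$. An expanding GRS is \emph{asymptotically $(\cS,\bar g_\infty)$-conical} if the complement of a compact set can be identified with $(r_0,\infty)\times\cS$ so that $|\bar\nabla^j(g-\bar g)|=O(r^{-\eps-j})$ for some $\eps>0$ and all $j\geq0$.
\end{definition}

We call $(\cS,\bar g_\infty)$ the \emph{link}. Write $\Delta_f=\Delta+\nabla_{\nabla f}$. The stability operator on symmetric $2$-tensors and its quadratic form are
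\[
Lh=\Delta_fh+2\Rm(h),\qquad \cE[h]=\int_M\big(|\nabla h|^2-2\inner{\Rm(h)}{h}\big)e^f,
\]
with the convention $\Rm(g)=\Ric$. A GRS is \emph{strictly linearly stable} if $\cE[h]\geq c\int|h|^2e^f$ for some $c>0$ and all compactly supported $h$.

Let $\I$ denote the isometry group. Extending the method of Brendle \cite{brendle13,brendle14}, Law \cite[Theorem 1.4]{law} proved for both classes of solitons the \emph{symmetry principle}
\begin{equation}\label{eq:law}
\dim\I(M,g)\geq\dim\I(\cS,\bar g_\infty)-d,\qquad d=\dim\ker_{L^2(e^f)}(L).
\end{equation}
He deduced that a soliton with homogeneous link has cohomogeneity one if $d$ is small enough. Since $d$ is not known for an unknown soliton, one would like these statements to hold without reference to $d$. We prove that they do for round cones, and that they do not in general.

\subsection{Characterization of Bryant expanding solitons}

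\begin{theorem}\label{thm:bryant}
Let $n\geq3$ and $\alpha>0$. Every asymptotically $(\Sph^{n-1},\alpha g_{\Sph^{n-1}})$-conical expanding GRS is isometric to the rotationally symmetric Bryant expanding soliton on $\R^n$ with this link.
\end{theorem}

Chodosh \cite{chodosh} proved this for solitons of positive sectional curvature, which requires $\alpha<1$. Law \cite[Theorem 1.5]{law} proved it when $d\leq n-2$ (or $d\leq1$ if $n=4$), and left open whether this bound can be dropped, here and in the steady case. Chan and Lai \cite{chan-lai} recently settled the steady case on manifolds. Theorem \ref{thm:bryant} settles the expanding case, including negatively curved cones and orbifolds.

The proof has the same outline as that of Chan--Lai, which in turn recalls uniqueness proofs in relativity \cite{bunting,beig-simon}: compare the scalar curvature with that of the model, make a conformal change, and apply the positive mass theorem. Their comparison slides the model by adding a constant to $f$, a freedom which normalized expanders do not have. We slide through the family of Bryant expanders instead. This needs a new estimate to get started, since the scalar curvature has no sign.

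\subsection{Symmetry breaking}

\begin{theorem}\label{thm:expanding}
For every $n\geq4$, there is an asymptotically conical expanding GRS on a smooth manifold $M^n$ whose link is a flat torus $\T^{n-1}$, and for which $\dim\I(M,g)=2$. In particular, the link is homogeneous, but the soliton does not have cohomogeneity one.
\end{theorem}

\begin{theorem}\label{thm:steady}
For every $n=4j\geq8$, there is an asymptotically $\cS$-cylindrical steady GRS $(M^n,g,f)$, with $\cS$ a lens space and with orbifold singular set of codimension $2j+2$, such that
\[
\dim\I(\cS,\bar g_\infty)=2j^2,\qquad \dim\I(M,g)=2j^2-(n-4).
\]
\end{theorem}

Thus in neither class can the term $d$ in \eqref{eq:law} be omitted, or replaced by a constant independent of $n$. By \eqref{eq:law}, these examples have $d\geq n-3$ and $d\geq n-4$, respectively.

Both theorems come from one construction (Theorem \ref{thm:surgery}). We divide a symmetric soliton by a large cyclic subgroup of a circle action, and replace a neighborhood of one short orbit by a small Riemannian Schwarzschild metric. The choice of orbit breaks the symmetry, but its effect at infinity is exponentially small. The idea is suggested by the localized black holes of the physics literature, conjectured in \cite{amw} and found numerically in \cite{ft}. Other Schwarzschild gluings are discussed in \cite{anderson,hintz}.

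For Theorem \ref{thm:steady} we start from Appleton's noncollapsed steady solitons \cite{appleton}, and we need the following result. For $m=2$, it is known for all $k\geq3$ by \cite{law-appleton}.

\begin{theorem}\label{thm:appleton}
For each $m\geq2$ and all sufficiently large $k$, Appleton's soliton on $\mathcal O_{\CP^{m-1}}(-k)$ is strictly linearly stable.
\end{theorem}

\begin{remark}
The examples in Theorem \ref{thm:steady} have orbifold points and inhomogeneous links. We do not decide whether steady solitons with homogeneous quotient links must have cohomogeneity one; see \cite{chan-lai,deng-wang}. Nor do we show that our examples attain equality in \eqref{eq:law}.
\end{remark}

\subsection*{Structure of the paper}
Section \ref{sec:geometry} contains preliminaries. In \S\ref{sec:bryant}, we prove Theorem \ref{thm:bryant}. The surgery construction occupies \S\ref{sec:surgery}. We apply it in \S\ref{sec:expanding} to prove Theorem \ref{thm:expanding}, and in \S\ref{sec:steady}, after establishing Theorem \ref{thm:appleton}, to prove Theorem \ref{thm:steady}.

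\section{Geometry of steady and expanding solitons}\label{sec:geometry}

\subsection{The soliton equations and their linearization}

Put $\Lambda(f)=1$ if $\nu=0$, and $\Lambda(f)=f$ if $\nu=1$. By scaling a steady metric, or adding a constant to an expanding potential, we normalize our solitons so that
\begin{equation}\label{eq:norm}
\Delta_ff=\Lambda(f),\qquad\text{and hence}\qquad R=\Lambda(f)-|\nabla f|^2-\tfrac{\nu n}{2}.
\end{equation}
In both classes, $f\to\infty$ and $|\nabla^j\Rm|\to0$ at infinity, and $|\nabla f|^2\leq\Lambda(f)$; see \cite[\S2]{law}.

For an arbitrary pair $(g,f)$, write $\dv_f=e^{-f}\dv e^f$ and
\[
E=\Ric-\nabla^2f+\tfrac\nu2g,\qquad S=\tr E-\Delta_ff+\Lambda(f).
\]
Normalized solitons are the zeros of $(E,S)$. We identify vector fields with $1$-forms. The contracted Bianchi identity and the Ricci identity give
\begin{equation}\label{eq:bianchi}
2\dv_fE=dS,\qquad \dv_f\Lie_Vg-d\dv_fV=\Delta_fV+E(V)-\tfrac\nu2V .
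\end{equation}

\begin{lemma}\label{lem:lin}
For a variation $(\dot g,\dot f)$, put $h=\dot g$, $\psi=\dot f+\frac12\tr h$, and $V=\dv_fh-d\psi$. Then
\[
\Lie_Vg-2\dot E=Lh-Eh-hE,\qquad \dv_fV-\dot S=(\Delta_f-\nu)\psi+\inner{E}{h}.
\]
\end{lemma}
\begin{proof}
With $\Delta_L$ the Lichnerowicz Laplacian, combine the standard formulas
\begin{gather*}
-2(\Ric)^{\cdot}=\Delta_Lh-\Lie_{\dv h-\frac12d\tr h}\,g,\qquad
2(\nabla^2f)^{\cdot}=\Lie_{\nabla f}h+\Lie_{\nabla\dot f-h(\nabla f)}\,g,\\
(\Delta_ff)^{\cdot}=\Delta_f\dot f-\inner{V}{\nabla f}-\inner{h}{\nabla^2f}.\qedhere
\end{gather*}
\end{proof}

\subsection{Asymptotically conical ends}

We say that a tensor on an end \emph{decays rapidly} if it and all its derivatives decay faster than every power of the distance. The following is a weak form of known estimates; compare \cite{deruelle}.

\begin{lemma}\label{lem:end}
On an asymptotically conical expanding GRS, $f>0$ and
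\[
4fR=R_{\bar g_\infty}-(n-1)(n-2)+o(1).
\]
If two such solitons have isometric links, then their ends can be identified so that the differences of their metrics and of their potentials decay rapidly.
\end{lemma}
\begin{proof}
Positivity follows from $\Delta_ff=f$ and the strong maximum principle. By \cite[\S3.1]{cds}, whose argument takes place on the end, there are coordinates in which $\nabla f=\frac r2\del_r$ and $|\bar\nabla^j(g-\bar g)|=O(r^{-2-j})$ for all $j$. By \eqref{eq:norm}, $f=r^2/4+O(1)$, which gives the expansion of $fR$.

Let $\delta_t$ be the dilation $r\mapsto r/\sqrt t$. Then $g(t)=t\delta_t^*g$ is a Ricci flow which converges to $\bar g$ in $C^\infty_{\rm loc}$ as $t\to0$. By the flow equation, $g(t)$ is smooth up to $t=0$, and its Taylor series in $t$ is determined by $\bar g$. Two such flows therefore agree to infinite order in $t$ on a fixed annulus. Undoing the dilation proves the claim for the metrics. The claim for the potentials follows from $f=R+|\frac r2\del_r|_g^2+\frac n2$.
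\end{proof}

\subsection{Model expanders}

For $2\leq q\leq n$ and a flat torus $(\T^{n-q},|d\theta|^2)$, consider on $\R^q\times\T^{n-q}$ the ansatz
\begin{equation}\label{eq:ansatz}
g=ds^2+a(s)^2g_{\Sph^{q-1}}+b(s)^2|d\theta|^2,\qquad f=f(s),\qquad b(0)=1,\quad f(0)=\lambda .
\end{equation}
If $q=n$ we omit $b$, and obtain Bryant's expanders \cite{bryant}. Solitons of this kind are well known (see also \cite{bdgw}), but we need to control their dependence on $\lambda$.

\begin{lemma}\label{lem:ode}
For each $\lambda>0$ there is a unique normalized expanding GRS \eqref{eq:ansatz}. It is asymptotically conical, $f''>0$, and $a/s$, $b/s$ have positive limits as $s\to\infty$. Moreover, with $A(\lambda)=\lim a/s$:
\begin{enumerate}[label=(\alph*)]
\item $A$ is analytic, and $\del_\lambda\log a\to A'/A$ as $s\to\infty$;
\item $f\sim s^2/4$ and $4fR\to(q-1)(q-2)A^{-2}-(n-1)(n-2)$, locally uniformly in $\lambda$;
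\item $A(\lambda)\to\infty$ as $\lambda\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $(a_1,d_1,\mu_1)=(a,q-1,q-2)$ and $(a_2,d_2,\mu_2)=(b,n-q,0)$. Let $\ell_i=a_i'/a_i$, $H=\sum d_i\ell_i$, $J=e^fa^{d_1}b^{d_2}$, and $\xi=J'/J=H+f'$. The equations are
\begin{equation}\label{eq:ode}
\ell_i'+\xi\ell_i=\tfrac12+\mu_ia_i^{-2},\qquad f''+\xi f'=f,\qquad \xi'=\tfrac12-\textstyle\sum d_i\ell_i^2 .
\end{equation}
Let $x=\log(a/s)$ and $\mathbf u=(x/s,x',\ell_2,f-\lambda,f')$. The first two equations take the form $s\mathbf u'=\mathsf A\mathbf u+sG(s,\mathbf u,\lambda)$ with $\mathbf u(0)=0$. Here $G$ is entire, and the constant matrix $\mathsf A$ has the simple eigenvalue $0$ and the negative eigenvalues $-2$, $3-2q$, $1-q$. Equivalently,
\begin{equation}\label{eq:ivp}
\mathbf u(s)=s\int_0^1t^{-\mathsf A}G(ts,\mathbf u(ts),\lambda)\,dt .
\end{equation}
For small $s$ this is a contraction, as is its linearization. The solution is therefore unique and holomorphic in $(s,\lambda)$, and by uniqueness it has the parity needed for smoothness. At this point $E=S\,ds^2$, so \eqref{eq:bianchi} gives $(J^2S)'=0$. Hence $S=0$, which is the third equation.

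From \eqref{eq:ode}, the functions $J\ell_i$ and $Jf'$ increase. So does $Jf''$, because $(Jf'')'=Jf'(1-\xi')$. Thus $\ell_i,f',f''>0$, and $\xi'\leq\frac12$ gives existence for all $s$. Since $H'\leq\frac12-\frac{H^2}{n-1}$, $H$ is bounded for $s\geq1$. There $f'''\geq f'(\frac12-Cf'')$, so $f''\geq c>0$ and $\xi\geq cs$.

We now use repeatedly that $z'+\xi z=O(s^j)$ implies $z=O(s^{j-1})$, also for one-sided bounds. First $\ell_i=O(s^{-1})$, and so $\xi=s/2+O(1)$. Next, $z_i=s\ell_i-1$ satisfies
\begin{equation}\label{eq:z}
z_i'+\xi z_i=\ell_i+\mu_isa_i^{-2}+(s/2-\xi).
\end{equation}
This gives $z_i\geq-C/s$, hence $a_i\geq cs$, hence $z_i=O(s^{-1})$. Differentiating \eqref{eq:z} gives $z_i^{(j)}=O(s^{-1-j})$ by induction. As $(\log(a_i/s))'=z_i/s$, the soliton is asymptotically conical.

These bounds are uniform for complex $\lambda$ near a given $\lambda_0>0$. Indeed, fix a large $s_1$, and take $\lambda$ so close to $\lambda_0$ that the bounds hold at $s_1$. As long as $|z_i|\leq\frac12$ beyond $s_1$, we have $|a_i|^2\geq cs$ and $|\xi-s/2|\leq C$. Then \eqref{eq:z} gives $|z_i|\leq C/s$ with $C$ independent of $s_1$, so the condition $|z_i|\leq\frac12$ persists. Thus $\log(a/s)$ converges uniformly on a complex neighborhood of $\lambda_0$, which proves (a). Part (b) follows from $R=d_1\mu_1a^{-2}-2H'-H^2-\sum d_i\ell_i^2$.

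Finally, $\Delta_f\log(a^2/f)=2\mu_1a^{-2}+(f'/f)^2>0$, so $a^2/f$ increases to $4A^2$. At a fixed small $s$, as $\lambda\to0$, $f(s)\to0$ while $a(s)$ has a positive limit. This proves (c).
\end{proof}

\section{Characterization of Bryant expanding solitons}\label{sec:bryant}

Throughout this section, $(M,g,f)$ is as in Theorem \ref{thm:bryant}, and $W=|\nabla f|^2$.

\subsection{A sharp gradient comparison}

On the model \eqref{eq:ansatz} with $q=n$, define
\[
w=(f')^2,\qquad\gamma=f'',\qquad\beta=f'a'/a,\qquad\kappa=(\gamma-\beta)/w .
\]
These functions are even in $s$, and $\gamma(0)=\beta(0)=\lambda/n$. We may therefore regard them as smooth functions of $t=f(s)\in[\lambda,\infty)$. They satisfy
\begin{equation}\label{eq:model}
w_t=2\gamma,\qquad t=w+n\beta+\kappa w .
\end{equation}

\begin{lemma}\label{lem:kappa}
We have $1-w_{tt}=2\gamma+2(n-1)\beta\kappa$. If $\lambda<n/2$, then $\kappa\geq0$.
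\end{lemma}
\begin{proof}
Put $D=\gamma-\beta$, $F=\frac12-\gamma$, and $\ell=a'/a$. Differentiating in $s$, and using $(n-1)a''/a=F$ and \eqref{eq:model}, we get
\[
\beta'=\ell D+\tfrac{1}{n-1}f'F,\qquad\gamma'=f'F-(n-1)\ell D .
\]
Since $w_{tt}=2\gamma'/f'$, the first claim follows. Also $(e^fF)'=(n-1)\ell e^fD$ and $(a^nD)'=\frac{n-2}{n-1}f'a^nF$. So if $F(0)>0$, then $F,D>0$ for all $s>0$.
\end{proof}

If $\lambda\leq\min_Mf$, we may evaluate the model functions at $t=f$. Set
\[
P=P_\lambda=W-w(f),\qquad B=\nabla^2f-\beta g-\kappa\,df\otimes df .
\]
By \eqref{eq:norm}, $-P$ is the excess of $R$ over the scalar curvature of the model. The next identity is the expanding analog of \cite[Lemma 4.1]{chan-lai}.

\begin{lemma}
On $M$,
\begin{equation}\label{eq:P}
\Delta_fP-2\kappa\inner{\nabla f}{\nabla P}=2|B|^2+2\big(\gamma-2\beta+(n-1)\beta\kappa\big)P-2\kappa^2P^2 .
\end{equation}
In particular, if $P\leq0$, then either $P<0$ everywhere, or $P\equiv0$ and $B\equiv0$.
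\end{lemma}
\begin{proof}
Bochner's formula gives $\Delta_fW=2|\nabla^2f|^2+W$. Also $\Delta_fw(f)=2\gamma f+w_{tt}W$, and
\[
|\nabla^2f|^2=|B|^2+2\beta(f-W)+\kappa\inner{\nabla f}{\nabla P}+2\kappa\gamma W-n\beta^2-2\beta\kappa W-\kappa^2W^2 .
\]
So $\Delta_fP-2\kappa\inner{\nabla f}{\nabla P}-2|B|^2$ is the sum of $(1-4\beta-w_{tt}+4\kappa^2w)W-2\kappa^2W^2$ and a function of $f$. The same computation on the model shows that this sum vanishes when $W=w$. It therefore equals $(1-4\beta-w_{tt})P-2\kappa^2P^2$, and Lemma \ref{lem:kappa} gives \eqref{eq:P}. The last claim is the strong maximum principle.
\end{proof}

\begin{lemma}\label{lem:start}
If $\lambda<\min\{\frac n2,\min_Mf\}$ and $P_\lambda<0$ near infinity, then $P_\lambda\leq0$ on $M$.
\end{lemma}
\begin{proof}
Let $\theta=2/n$. If the claim fails, then $e^{\theta f}P$ has a positive maximum. At that point $W>0$, $\nabla P=-\theta P\nabla f$, and the left side of \eqref{eq:P} is at most $(-\theta f+\theta^2W+2\theta\kappa W)P$. With $e=\nabla f/|\nabla f|$, the formula for $\nabla P$ gives $B(e,e)=-(\kappa+\frac1n)P$. By \eqref{eq:model}, $\tr B=-(1+\kappa)P$. Hence
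\[
|B|^2\geq B(e,e)^2+\frac{(\tr B-B(e,e))^2}{n-1}=\Big(\kappa^2+\theta\kappa+\frac\theta2\Big)P^2 .
\]
Insert this in \eqref{eq:P}, divide by $P$, and use \eqref{eq:model} and $\gamma=\beta+\kappa w$. The result is
\[
0\geq\theta(1-\theta)W+(2-\theta)\kappa w+2(n-1)\beta\kappa .
\]
The right side is positive by Lemma \ref{lem:kappa}, a contradiction.
\end{proof}

\begin{proposition}\label{prop:comparison}
There exists $\lambda\leq\min_Mf$ such that $A(\lambda)^2=\alpha$ and $P_\lambda\leq0$.
\end{proposition}
\begin{proof}
By Lemmas \ref{lem:end} and \ref{lem:ode}(b), at infinity
\begin{equation}\label{eq:Plimit}
4fP_\lambda\to(n-1)(n-2)\big(A(\lambda)^{-2}-\alpha^{-1}\big),
\end{equation}
locally uniformly in $\lambda$. By Lemma \ref{lem:ode}(c), choose $\lambda_0<\min\{\frac n2,\min f\}$ with $A(\lambda_0)^2>\alpha$. Let $[\lambda_0,\lambda_*)$ be the maximal such interval on which $A^2>\alpha$. Let $I$ be the set of $\lambda$ in this interval for which $f\geq\lambda$ and $P_\lambda\leq0$ on $M$.

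The set $I$ is relatively closed, and it contains $\lambda_0$ by Lemma \ref{lem:start}. If $\lambda\in I$, then $P_\lambda<0$ everywhere by \eqref{eq:P} and \eqref{eq:Plimit}. In particular $w(f)>0$, so $f>\lambda$. These strict inequalities persist for nearby $\lambda$, by \eqref{eq:Plimit} near infinity and by continuity on compact sets. Thus $I=[\lambda_0,\lambda_*)$. It follows that $\lambda_*\leq\min f$, and $\lambda_*$ has the required properties.
\end{proof}

\subsection{The positive mass theorem on orbifolds}

Call an end \emph{rapidly Euclidean} if it has coordinates on the exterior of a ball in $\R^n$ in which $g-g_{\R^n}$ decays rapidly. Such an end has mass zero. We use the following case of the extension, due to Brendle and Wang, of the Schoen--Yau positive mass theorem \cite{sy79,sy22}.

\begin{theorem}[{\cite[Theorem 1.5]{brendle-wang}}]\label{thm:pmt}
Let $(N^n,g)$, $n\geq3$, be a complete connected manifold with a rapidly Euclidean end, and with no other end if $n=3$. Let $\rho>0$ be smooth and equal to $1$ on that end. Then
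\[
R_\rho:=R-2\Delta\log\rho-\tfrac{n+1}{n+2}|d\log\rho|^2
\]
is not everywhere positive.
\end{theorem}

Indeed, otherwise $(N,g,\rho,\frac12R_\rho)$ would be an $n$-dataset of mass zero in their terminology. We remove orbifold points by a conformal blow-up, an idea taken from \cite{bhhsz,brendle-wang}.

\begin{lemma}\label{lem:pmt}
Let $(N^n,g)$ be a complete connected orbifold with singular set of codimension at least four, whose only end is rapidly Euclidean. Then $R$ is not everywhere positive.
\end{lemma}
\begin{proof}
Suppose $R>0$. By Theorem \ref{thm:pmt}, the singular set $\Sigma$ is nonempty, so $n\geq4$. Cover $\Sigma$ by finitely many small geodesic balls $U_i/\Gamma_i$. Choose cutoffs $\chi_i\geq0$, supported in much smaller concentric balls, with $\sum\chi_i\geq1$ near $\Sigma$. For $1\neq\sigma\in\Gamma_i$, let $d_\sigma$ be the distance to the fixed set of $\sigma$, a submanifold of codimension at least four. Then $\Delta d_\sigma\geq3/d_\sigma-C$, so $\Delta d_\sigma^{-7/4}\leq-\frac14d_\sigma^{-15/4}$. Put $v_0=\sum_i\chi_i\sum_{\sigma}d_\sigma^{-7/4}$, and let $d_\Sigma$ be the distance to $\Sigma$. Near $\Sigma$,
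\[
v_0\geq d_\Sigma^{-7/4},\qquad\Delta v_0\leq-\tfrac14d_\Sigma^{-15/4}+Cd_\Sigma^{-11/4}<0 .
\]
On $N\setminus\Sigma$, set $v=1+\eps v_0$, $\hat g=v^{2x}g$, and $\rho=v^{-y}$, where $x=\frac47$ and $y=\frac{n+2}{n+1}((n-2)x-1)$. Since $v^x\geq c/d_\Sigma$, the metric $\hat g$ is complete. The conformal change formulas give
\[
v^{2x}\hat R_\rho=R-\frac{2(n+2+3x)}{n+1}\,\frac{\Delta v}{v}+\frac{n+2+6x-3(n-2)x^2}{n+1}\,\frac{|dv|^2}{v^2}.
\]
The last coefficient is positive because $3x^2<1$. Also $\Delta v\leq C\eps$, and $v-1$ has compact support in $N$. So $\hat R_\rho>0$ for small $\eps$, contradicting Theorem \ref{thm:pmt}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bryant}}

Take $\lambda$ from Proposition \ref{prop:comparison}. Suppose first that $P<0$ everywhere, so that $f>\lambda$.

On the model, define $\varrho$ by $\varrho'/\varrho=1/a$ and $\varrho\sim s$ at $s=0$. Then $\phi=(\varrho/a)^{(n-2)/2}$ is a smooth positive function of $t\in[\lambda,\infty)$. Multiplying the model metric by $\phi^{4/(n-2)}$ gives the Euclidean metric $d\varrho^2+\varrho^2g_{\Sph^{n-1}}$. At infinity, $\varrho$ is comparable to $s^{1/A}$, and $\log\varrho$, $\log\phi$ have bounded derivatives. By Lemma \ref{lem:end}, the metric
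\[
\tilde g=\phi(f)^{4/(n-2)}g
\]
on $M$ therefore has a rapidly Euclidean end.

Let $c_n=\frac{4(n-1)}{n-2}$, $y=c_n\phi_t/\phi$, $\bar y=1-\frac n{2t}$, and $\Theta[y]=y_t+y^2/c_n-y+1$. By \eqref{eq:norm},
\[
\phi^{-1}(-c_n\Delta+R)\phi(f)=f(\bar y-y)-\Theta[y]\,W .
\]
On the model the left side vanishes, so
\begin{equation}\label{eq:Theta}
w\,\Theta[y]=t(\bar y-y),\qquad\text{and on $M$,}\qquad\phi^{4/(n-2)}R_{\tilde g}=-\Theta[y]\,P .
\end{equation}
By the first identity, $v=\bar y-y$ satisfies
\[
v_t+\Big(\frac tw-1+\frac{y+\bar y}{c_n}\Big)v=\Theta[\bar y]=\frac n{2t^2}+\frac{\bar y^2}{c_n}+\frac n{2t}>0 .
\]
Since $t/w\sim\frac{n}{2(t-\lambda)}$, the integrating factor of this equation vanishes at $t=\lambda$. Hence $v>0$, and so $\Theta[y]>0$, for $t>\lambda$. Now \eqref{eq:Theta} gives $R_{\tilde g}>0$, contradicting Lemma \ref{lem:pmt}.

Thus $P\equiv0$ and $B\equiv0$. Define $s$ on $M$ by requiring that $f$ equal the model potential at $s$. On $\{f>\lambda\}$ we have $|\nabla s|=1$, and the level sets are umbilic with principal curvatures $a'/a$. So this set is $(0,\infty)\times\Sph^{n-1}$ with a metric $ds^2+a(s)^2\hat g$. Since $A(\lambda)^2=\alpha$, the metric $\hat g$ is the unit round metric. The set $\{f=\lambda\}$ is finite, because $\nabla^2f=\frac\lambda ng$ there. So $M$ is the completion of $\{f>\lambda\}$, which is the Bryant expander. Finally, for two solitons with the same link we may choose the same $\lambda_0$ in Proposition \ref{prop:comparison}, and we obtain the same $\lambda$. \qed

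\section{Surgery along a short orbit}\label{sec:surgery}

In this section, we prove the following result.

\begin{theorem}\label{thm:surgery}
Let $(M^n,g_0,f_0)$, $n\geq4$, be an asymptotically cylindrical steady or asymptotically conical expanding GRS on a manifold. Let $K$ be a compact group of isometries preserving $f_0$, let $T\subset K$ be a normal circle subgroup, and let $\cC$ be a $K$-invariant $T$-orbit on which $T$ acts freely. Assume that:
\begin{enumerate}[label=(\roman*)]
\item there is no nonzero $K$-invariant normal vector field along $\cC$;
\item there is no nonzero $K$-invariant $h$ with $Lh=0$ and $|h|=O(e^{-3f_0/4})$.
\end{enumerate}
For $\Z_p\subset T$, form $M_p$ from $M/\Z_p$ by replacing a tubular neighborhood $\Sph^1\times B^{n-1}$ of $\cC/\Z_p$ with $B^2\times\Sph^{n-2}$, using a $T$-invariant framing. Then for all large $p$, $M_p$ carries a $K$-invariant GRS $(g,f)$ such that $g-g_0$, $f-f_0$, and all their derivatives are $O(e^{-f_0/2})$ at infinity. Moreover,
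\[
\dim K\leq\dim\I(M_p,g)\leq\dim G_\cC,
\]
where $G_\cC$ is the group of isometries of $(M,g_0)$ which commute with $T$ and preserve $\cC$.
\end{theorem}

\subsection{The Schwarzschild metric}

The Riemannian Schwarzschild metric on $\R^2\times\Sph^{n-2}$ is the complete Ricci-flat metric
\[
g_{\rm S}=U\,d\tau^2+U^{-1}dr^2+r^2g_{\Sph^{n-2}},\qquad U=1-r^{3-n},\quad r\geq1,\quad\tau\in\R/\tfrac{4\pi}{n-3}\Z .
\]
It is invariant under $O(2)\times O(n-1)$. In coordinates $(\tau,x)$, with $x\in\R^{n-1}$ and $|x|=r$, it equals $d\tau^2+|dx|^2+O(r^{3-n})$. The next lemma is a form of linearized black hole uniqueness; compare \cite{kodama}. We give a direct proof, using the level set coordinates of Israel \cite{israel}.

\begin{lemma}\label{lem:schw}
Let $K\subset O(2)\times O(n-1)$ be a closed subgroup which contains $SO(2)$ and fixes no nonzero vector of $\R^{n-1}$. If $h$ is $K$-invariant, $\Delta h+2\Rm(h)=0$, and $|h|=O(r^{-1/2})$, then $h=0$.
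\end{lemma}
\begin{proof}
By elliptic estimates, all decay statements below hold with derivatives. The trace and divergence of $h$ are harmonic and decay, so they vanish. Thus $h$ is an infinitesimal Ricci-flat deformation. The components of $h$ in the coordinates $(\tau,x)$ have Euclidean Laplacian $O(r^{1/2-n})$. Hence $h=Cr^{3-n}+O(r^{5/2-n})$ for a constant matrix $C$. Since $\dv h=0$, only $C_{\tau\tau}$ can be nonzero, and $\tr h=0$ then gives $C=0$. So $h=O(r^{5/2-n})$.

We claim that $h=\Lie_Zg_{\rm S}$ for an $SO(2)$-invariant field $Z=O(r^{1/2})$. We treat separately the odd and even parts of $h$ under $\tau\mapsto-\tau$.

\emph{The odd part} vanishes on $\{r=1\}$ by $SO(2)$-invariance. It therefore equals $U(d\tau\otimes\omega+\omega\otimes d\tau)$ for a smooth invariant $1$-form $\omega$ with $\omega(\del_\tau)=0$. The linearized equation is $\dv(U\,d\omega)=0$. Pairing with $\omega$ and integrating by parts gives $d\omega=0$. So $\omega=d\varphi$ with $\varphi$ bounded, and we take $Z=\varphi\,\del_\tau$.

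\emph{For the even part}, first subtract the Lie derivative of $g_{\rm S}$ along $(h_{\tau\tau}/U')\del_r$. This field is $O(r^{1/2})$, and it is smooth because $h_{\tau\tau}/U$ and $U\del_r=\nabla r$ are smooth. Next remove the terms mixing $dr$ with the sphere, using a field tangent to the spheres obtained by integrating from $r=\infty$. This field is also smooth and $O(r^{1/2})$. We are left with
\[
h'=2u\,U^{-1}dr^2+r^2k,\qquad u,k=O(r^{-1/2}),
\]
where $k$ is an $r$-dependent symmetric tensor on the unit sphere. Smoothness of $h'$ forces $u=0$ at $r=1$.

The metrics $g_t=U\,d\tau^2+e^{2tu}U^{-1}dr^2+r^2(g_{\Sph^{n-2}}+tk)$ are Ricci-flat modulo $t^2$. Let $v=\frac12\log U$ on $\{r>1\}$. The $\tau\tau$ component of the equation says that $\Delta_{g_t}v=0$ modulo $t^2$. This means $\del_r(\tr k-2u)=0$, so $\tr k=2u$. Let $W=|\nabla v|_{g_t}^2=e^{-2tu}W_0(v)$. The Hessian of $v$ has diagonal entries $W$ and $\frac12\del_vW$ in the unit $\tau$ and $r$ directions. Its off-diagonal part and its trace-free spherical part are $O(t)$. Thus, modulo $t^2$, Bochner's formula reads
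\[
\tfrac12\Delta_{g_t}W=W^2+\tfrac14(\del_vW)^2+\tfrac1{n-2}\big(W+\tfrac12\del_vW\big)^2 .
\]
On each side, the terms without derivatives of $u$ equal $e^{-4tu}$ times their value at $t=0$, so they cancel. Therefore $\Delta u+c(r)\del_ru=0$ on $\{r>1\}$ for a smooth function $c$. The maximum principle gives $u=0$, and so $\tr k=0$.

The Codazzi equation now gives $\del_r\dv_{\Sph^{n-2}}k=0$, so $\dv_{\Sph^{n-2}}k=0$. Hence $h'=r^2k$ is trace-free and divergence-free, and so $\Delta h'+2\Rm(h')=0$. But $\inner{\Rm(h')}{h'}=-r^{1-n}|h'|^2$. Thus $|h'|^2$ is subharmonic, and $h'=0$. This proves the claim.

After averaging, $Z$ is $K$-invariant. Since $\Delta Z=\dv h-\frac12d\tr h=0$, the components of $Z$ have Euclidean Laplacian $O(r^{-5/2})$. So $Z$ tends to a constant vector at infinity. By $K$-invariance, this vector is $c\,\del_\tau$. The maximum principle gives $Z=c\,\del_\tau$, and hence $h=0$.
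\end{proof}

\subsection{The approximate soliton}

A $T$-invariant orthonormal frame gives normal coordinates $(\tau,x)$ around $\cC$, with $\tau$ the arclength on $\cC$. Put $r=|x|$. The coefficients of $g_0$ do not depend on $\tau$, and $g_0=d\tau^2+|dx|^2+O(r)$. As $K$ normalizes $T$, it acts by maps $(\tau,x)\mapsto(\pm\tau+c,Ax)$ with constant $A\in O(n-1)$. By (i), these matrices have no common nonzero fixed vector.

Define $\eps$ by $\frac{4\pi\eps}{n-3}=\operatorname{length}(\cC)/p$. Identify the coordinates $(\tau,x)$ on $M/\Z_p$ with $\eps$ times the Schwarzschild coordinates. Using a cutoff function of $r/\sqrt\eps$, interpolate between $(\eps^2g_{\rm S},f_0(\cC))$ on $\{\eps\leq r\leq\sqrt\eps\}$ and $(g_0,f_0)$ on $\{r\geq2\sqrt\eps\}$. This defines a $K$-invariant pair $(g_\eps,f_\eps)$ on $M_p$. Extend $r$, independently of $p$, to a positive $K$-invariant function which is constant outside a neighborhood of $\cC$. Set
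\[
\rho=r\,\Lambda(f_\eps)^{-1/2},\qquad w=r^{-1/2}e^{-3f_\eps/4}.
\]
We measure tensors on balls of radius comparable to $\rho$, lifted to $M$ where $r\geq2\eps$. On these balls, uniformly in $p$, the rescaled metric $\rho^{-2}g_\eps$ has bounded geometry, $f_\eps$ has bounded derivatives in that metric, and $w$ varies by a bounded factor.

For $K$-invariant pairs $z=(h,\psi)$ of a symmetric $2$-tensor and a function, let $\|z\|_X$ be the supremum over these balls of $w^{-1}$ times the scale-invariant $C^{2,1/2}$ norm. Let $\|z\|_Y$ be the supremum of $\rho^2w^{-1}$ times the scale-invariant $C^{0,1/2}$ norm. Let $\cP=(L,\Delta_f-\nu):X\to Y$, computed from $(g_\eps,f_\eps)$.

\begin{proposition}\label{prop:inverse}
For large $p$, $\cP$ is invertible, and $\|\cP^{-1}\|\leq C$ independently of $p$.
\end{proposition}
\begin{proof}
In this proof we write $f$ for $f_\eps$. Kato's inequality gives $(\Delta_f+C|\Rm|)|z|\geq-|\cP z|$ where $z\neq0$. By \eqref{eq:norm}, outside a set $\Omega=\{f\leq c\}$ with $c$ independent of $p$,
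\begin{equation}\label{eq:barrier}
(\Delta_f+C|\Rm|)e^{-\theta f}\leq-\tfrac18\Lambda e^{-\theta f}\qquad\text{for }\theta=\tfrac12,\tfrac34 .
\end{equation}
Let $N$ be a large multiple of $\|\cP z\|_Y+\sup_{\del\Omega}|z|/w$. The function $e^{f/2}(|z|-Ne^{-3f/4})$ tends to zero at infinity, and by \eqref{eq:barrier} it has no positive maximum outside $\Omega$. With the Schauder estimates, this gives
\[
\|z\|_X\leq C\big(\|\cP z\|_Y+\sup_\Omega|z|/w\big).
\]

Suppose that $\|z_p\|_X=1$ and $\|\cP z_p\|_Y\to0$ along a sequence $p\to\infty$. Then $|z_p|\geq cw$ at some points $x_p\in\Omega$. Rescale lengths by $r(x_p)$ and divide $z_p$ by $w(x_p)$. A subsequence converges to a nonzero limit $(h,\psi)$, and there are three cases.

\textbf{Case 1:} $r(x_p)\geq c>0$. The limit is a $K$-invariant solution on $M\setminus\cC$, bounded by $Cr^{-1/2}e^{-3f_0/4}$. As $\cC$ has codimension at least three, it is a distributional solution on $M$, hence smooth. Then $h=0$ by (ii), and $\psi=0$ by the maximum principle.

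\textbf{Case 2:} $r(x_p)\to0$ and $r(x_p)/\eps\to\infty$. The components of the limit are harmonic functions on $\R^{n-1}\setminus\{0\}$, bounded by $C|x|^{-1/2}$. They vanish.

\textbf{Case 3:} $r(x_p)\leq C\eps$. The limit is a solution on the Schwarzschild manifold, bounded by $Cr^{-1/2}$. Then $\psi$ is harmonic, hence zero, and $h=0$ by Lemma \ref{lem:schw}.

Each case is a contradiction, so $\|z\|_X\leq C\|\cP z\|_Y$ for large $p$. For surjectivity, fix $p$. By \eqref{eq:barrier}, there is an invariant compactly supported $\chi\geq0$ with $(\Delta_f-\chi)e^{-3f/4}\leq-\frac18\Lambda e^{-3f/4}$ everywhere. Solving Dirichlet problems on an exhaustion shows that $\Delta_f-\chi:X\to Y$ is invertible. It differs from $\cP$ by a compact operator, since $\rho^2(|\Rm|+\nu+\chi)\to0$ at infinity. So $\cP$ has index zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:surgery}}

Given $z=(h,\psi)$, define $g=g_\eps+h$, and define $f$ by $e^f\mathrm{dvol}_g=e^{f_\eps+\psi}\mathrm{dvol}_{g_\eps}$. Let $V$ be the $1$-form $\dv_{f_\eps}h-d\psi$, computed with $g_\eps$. We solve
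\[
\cF(z):=\big(\Lie_Vg-2E,\ \dv_fV-S\big)=0,
\]
where all operations in this formula refer to $(g,f)$.

For $(g_\eps,f_\eps)$, the pair $(E,S)$ is bounded on $\{r\leq\sqrt\eps\}$ and vanishes on $\{r\geq2\sqrt\eps\}$. In between, both of the interpolated pairs are within $C\sqrt\eps$ of $(d\tau^2+|dx|^2,f_0(\cC))$ in scale-invariant norms. Hence $\rho^2(E,S)=O(\eps^{1/2})$ in these norms. With Lemma \ref{lem:lin}, this gives
\[
\|\cF(0)\|_Y\leq C\eps^{3/4},\qquad\|D\cF(0)-\cP\|\leq C\eps^{1/2}.
\]
On each rescaled ball, $\rho^2\cF$ is a smooth function of the $2$-jet of $z$, with uniform bounds. Since $w\leq C\eps^{-1/2}$, the remainder $\mathcal Q(z)=\cF(z)-\cF(0)-D\cF(0)z$ satisfies
\[
\|\mathcal Q(z)-\mathcal Q(z')\|_Y\leq C\eps^{-1/2}(\|z\|_X+\|z'\|_X)\|z-z'\|_X
\]
when $\|z\|_X,\|z'\|_X\leq c\,\eps^{1/2}$. By Proposition \ref{prop:inverse}, the map $z\mapsto z-\cP^{-1}\cF(z)$ is a contraction on a ball of radius $C\eps^{3/4}$ for large $p$. Its fixed point solves a quasilinear elliptic system. It is therefore smooth, with $\rho^j|\nabla^jz|\leq C_j\eps^{3/4}w$ for all $j$. This gives the stated decay.

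We remove the gauge by the maximum principle, as in \cite{flw}. We have $2E=\Lie_Vg$ and $S=\dv_fV$, so \eqref{eq:bianchi} gives $\Delta_fV+E(V)=\frac\nu2V$. Hence
\begin{equation}\label{eq:gauge}
(\Delta_f+\nabla_V)|V|^2=2|\nabla V|^2+\nu|V|^2\geq0 .
\end{equation}
As $V\to0$ at infinity, $V=0$. So $(g,f)$ is a $K$-invariant GRS, and $\dim\I(M_p,g)\geq\dim K$.

It remains to bound the isometry group from above. We have $|\Rm_g|\leq Cr^{-2}$ everywhere, and $|\Rm_g|\geq c\,\eps^{-2}$ on $\{r=\eps\}$. So the set where $|\Rm_g|$ is maximal lies in $\{r\leq C\eps\}$. The distance $d_p$ to this set is preserved by all isometries. Lifted to $M$, the metrics $g$ converge to $g_0$ in $C^\infty_{\rm loc}(M\setminus\cC)$, and $d_p$ converges locally uniformly to the distance to $\cC$.

Suppose $\dim\I(M_p,g)\geq N$ for infinitely many $p$. Lift $N$ Killing fields, chosen to have orthonormal $1$-jets at a fixed point. Killing fields are determined by their $1$-jets through a linear ODE. So a subsequence converges to $N$ independent Killing fields of $g_0$ on $M\setminus\cC$. These are $T$-invariant, because the groups $\Z_p$ become dense in $T$. Their flows preserve the distance to $\cC$, so they are complete and extend to isometries of $M$ preserving $\cC$. Thus $N\leq\dim G_\cC$. \qed

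\section{Expanding solitons with flat torus links}\label{sec:expanding}

Let $n\geq4$, and consider the solitons \eqref{eq:ansatz} with $q=2$ on $M=\R^2\times(\R/\delta\Z)^{n-2}$. The functions $a,b,f$ do not depend on $\delta$. By Lemma \ref{lem:ode}(c), $A$ is not constant, so we may fix $\lambda$ with $A'(\lambda)\neq0$. Let
\[
K=O(2)\times\{\pm1\}^{n-3}\times O(2),
\]
where the factors act on $\R^2$, on the first $n-3$ circles, and on the last circle, respectively.

\begin{lemma}\label{lem:nondeg}
For small $\delta$, condition (ii) of Theorem \ref{thm:surgery} holds.
\end{lemma}
\begin{proof}
Let $h$ be $K$-invariant with $Lh=0$ and $|h|=O(e^{-3f/4})$. Its derivatives satisfy the same bound up to polynomial factors. Let $\tilde h$ be $h$ minus its average over translations of the torus. Covariant derivatives along unit vectors tangent to the torus differ from $b^{-1}\del_{\theta_i}$ by terms of size $b'/b$. Also $(b'/b)^2+|\Rm|\leq Cb^{-2}$. The Poincar\'e inequality on the torus therefore gives
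\[
0=\cE[\tilde h]\geq\int(2\pi^2\delta^{-2}-C)\,b^{-2}|\tilde h|^2e^f ,
\]
with $C$ independent of $\delta$. So $\tilde h=0$ for small $\delta$.

By $K$-invariance, $h$ is now diagonal, with entries depending only on $s$. The operator $L$ respects the splitting off of the trace-free torus part $\sum\varphi_ib^2d\theta_i^2$, and acts on it by $\varphi_i\mapsto\Delta_f\varphi_i$. This part vanishes by the maximum principle. Thus
\[
h=h_0\,ds^2+h_1a^2g_{\Sph^1}+h_2b^2|d\theta|^2 .
\]

Apply Lemma \ref{lem:lin} with $\psi=0$. It gives $2\dot E=\Lie_Vg$ and $\dot S=\dv_fV$, where $V=\dv_fh$. By \eqref{eq:bianchi}, $\Delta_fV=\frac12V$, so $V=0$. Hence $(h,-\frac12\tr h)$ solves the linearized soliton equations. Subtract from it $\Lie_Z(g,f)$, where $Z=\zeta\del_s$ and $\zeta=\frac12\int_0^sh_0$ is bounded. The result is a smooth solution of the linearization of \eqref{eq:ode}, with
\[
(\log a)^\cdot=\tfrac12h_1-\zeta a'/a,\qquad(\log b)^\cdot=\tfrac12h_2-\zeta b'/b .
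\]
Both expressions tend to zero at infinity. By uniqueness for the linearization of \eqref{eq:ivp}, the variation of $(\log a,b'/b,f)$ equals $c\,\del_\lambda(\log a,b'/b,f)$ for some constant $c$. Lemma \ref{lem:ode}(a) gives $cA'(\lambda)=0$, so $c=0$. Then $(\log b)^\cdot$ is constant, hence zero. So $h=\Lie_Zg$, and $\zeta=h_1a/(2a')=O(se^{-3f/4})$. Finally,
\[
\int|h|^2e^f=-2\int\inner{\dv_fh}{Z}e^f=0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expanding}]
Let $T$ rotate the last circle, and let $\cC$ be the orbit of the origin. Some element of $K$ acts as $-1$ on the normal bundle of $\cC$, so (i) holds. By Lemma \ref{lem:nondeg}, Theorem \ref{thm:surgery} applies. As $T$ acts freely, $M_p$ is a manifold. The resulting soliton has the same link as $M/\Z_p$, which is a flat torus.

On $M$, the scalar curvature is an analytic function of $s$, and it is not constant by Lemma \ref{lem:ode}(b). Every Killing field of $M$ therefore preserves $s$, and is an $s$-independent Killing field of the flat level tori. Those tangent to $\cC$ generate $SO(2)\times T$. So $\dim G_\cC=\dim K=2$, and $\dim\I(M_p,g)=2$.
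\end{proof}

\section{Steady solitons with lens space links}\label{sec:steady}

\subsection{Stability of Appleton's solitons}

For $k>m\geq2$, Appleton \cite{appleton} constructed a $U(m)$-invariant steady GRS on $\mathcal O_{\CP^{m-1}}(-k)$ which is asymptotically $\Sph^{2m-1}/\Z_k$-cylindrical. Away from the zero section,
\[
g=ds^2+a(s)^2\sigma^2+b(s)^2g_{\rm FS},\qquad f=f(s),
\]
where $\sigma^2+g_{\rm FS}$ is the unit round metric and $\sigma$ is the Hopf form. Here $a(0)=0$, $a'(0)=k$, and $Q=a/b\to1$ at infinity.

In this subsection only, we normalize by $b(0)=1$ and $f(0)=0$. Then $\Delta_ff=R+|\nabla f|^2=\mu^2$ for some $\mu>0$. Constants $c,C>0$ depend only on $m$. Put $N=2m-2$, $\ell_a=a'/a$, $\ell_b=b'/b$, and $\xi=f'+\ell_a+N\ell_b$. The soliton equations (see \cite[\S5.2]{law}) give
\begin{gather}
\ell_a'+\xi\ell_a=\frac{NQ^2}{b^2},\qquad\ell_b'+\xi\ell_b=\frac{2m-2Q^2}{b^2},\qquad f''+\xi f'=\mu^2,\label{eq:app}\\
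\xi'=-\ell_a^2-N\ell_b^2,\qquad(e^fb^{2m-1}Q')'=2m\,e^fb^{2m-3}Q(Q^2-1).\label{eq:app2}
\end{gather}

\begin{lemma}\label{lem:app}
For large $k$:
\begin{enumerate}[label=(\alph*)]
\item $0\leq Q\leq1$, $0\leq Q'\leq ke^{-f}$, $0\leq f'\leq\mu$, and $\ell_a,\ell_b\geq0$;
\item $\ell_b+\ell_a\ell_b+|\ell_b'|\leq C$ and $\ell_a\leq s^{-1}+C$;
\item $ck\leq\mu\leq7k$, $Q\geq c$ for $s\geq\frac1{2\mu}$, and $f'\geq\frac\mu2$ for $s\geq\frac5\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:app2}, $Q$ has no maximum greater than $1$, so $Q\leq1$. Then \eqref{eq:app} gives $\ell_a,\ell_b,f'\geq0$, and $R\geq0$ gives $f'\leq\mu$. The function $e^fb^{2m-1}Q'$ decreases from $k$. It stays nonnegative, since otherwise $Q$ could not tend to $1$. This proves (a).

As $\xi'\leq0$, the function $y=\xi\ell_b$ satisfies $y'\leq\xi(2m-y)$, and $y(0)=m$. So $y\leq2m$, which gives the first bound in (b). By \eqref{eq:app2}, $Q$ is concave, so $\ell_a-\ell_b=Q'/Q\leq1/s$.

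On $[0,\frac1{1+\mu}]$, both $f$ and $b$ are bounded, so \eqref{eq:app2} gives $Q'\geq ck$ there. As $Q\leq1$, we get $\mu\geq ck$. For $s\geq4/\mu$ we then have $\ell_a+N\ell_b\leq\mu/2$, so $f''\geq\mu^2/2$ wherever $f'\leq\mu/2$. Hence $f'\geq\mu/2$ for $s\geq5/\mu$. Therefore $1=\int Q'\,ds\leq k\int e^{-f}ds\leq7k/\mu$. Finally, $Q(\frac1{2\mu})\geq\frac{ck}{2\mu}\geq c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:appleton}]
All integrals are taken with weight $e^f$. Let $\Pi=ds^2+a^2\sigma^2$ be the orthogonal projection onto the tangent spaces of the fibers. It is smooth on $M$, and $|\Pi|^2=2$. Let $g_H=g-\Pi$, and let $\nabla^H$ denote the horizontal derivative. For compactly supported $h$, write $h=\varphi\Pi+\tilde h$ with $\tilde h\perp\Pi$ pointwise.

The fibers are totally geodesic, with Gauss curvature $K_0=-a''/a$. Put $\omega_0=f'+N\ell_b$. By \eqref{eq:app} and \eqref{eq:app2},
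\begin{equation}\label{eq:K0}
\ell_a\omega_0=K_0+NQ^2b^{-2},\qquad\omega_0'=K_0-N\ell_b^2 .
\end{equation}
In particular, $K_0\geq-N$. By the Gauss and Codazzi equations, the other curvature components in an adapted orthonormal frame are linear combinations of
\[
b''/b,\quad\ell_a\ell_b,\quad\ell_b^2,\quad b^{-2},\quad Q^2b^{-2},\quad Q'/b .
\]
By Lemma \ref{lem:app}, the last is at most $k$, and the others are bounded by $C$.

\emph{The part $\tilde h$.} Since $\tilde h$ is trace-free on the fibers, $K_0$ contributes $-K_0|\Pi\tilde h\Pi|^2$ to $\inner{\Rm(\tilde h)}{\tilde h}$. So $\inner{\Rm(\tilde h)}{\tilde h}\leq Ck|\tilde h|^2$. For a smooth function $\omega(s)$, expanding $\int(\del_su+\omega u)^2\geq0$ gives
\begin{equation}\label{eq:hardy}
\int(\del_su)^2\geq\int(\omega'+\xi\omega-\omega^2)u^2 .
\end{equation}
With $\omega=f'/2$ and $u=|\tilde h|$, this gives $\int|\nabla\tilde h|^2\geq\frac{\mu^2}4\int|\tilde h|^2$. Hence, for large $k$,
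\begin{equation}\label{eq:E1}
\cE[\tilde h]\geq ck^2\int|\tilde h|^2 .
\end{equation}

\emph{The cross term.} The tensor $\Pi$ is parallel along the fibers, and direct computation gives
\begin{gather*}
|\nabla\Pi|^2=2N(\ell_b^2+Q^2b^{-2}),\qquad\Rm(\Pi)=K_0\Pi+(Q^2b^{-2}-\ell_a\ell_b-b''/b)\,g_H,\\
\Delta_f\Pi=2\ell_b^2(g_H-N\,ds^2)+2Q^2b^{-2}(g_H-Na^2\sigma^2).
\end{gather*}
So $\nabla\Pi$, and the part of $L\Pi$ orthogonal to $\Pi$, are bounded by $C$. Therefore
\begin{equation}\label{eq:E2}
\big|\cE[h]-\cE[\varphi\Pi]-\cE[\tilde h]\big|=2\Big|\int\inner{2\nabla_{\nabla\varphi}\Pi+\varphi L\Pi}{\tilde h}\Big|\leq C\int(|\varphi|+|\nabla^H\varphi|)|\tilde h| .
\end{equation}

\emph{The part $\varphi\Pi$.} By the same formulas,
\[
\cE[\varphi\Pi]=2\int(|\nabla\varphi|^2-\mathcal V\varphi^2),\qquad\mathcal V=2K_0-N(\ell_b^2+Q^2b^{-2}).
\]
Fix a smooth function $\chi$ with $\chi(t)=t$ for $t\leq\frac12$ and $\chi(t)=-1$ for $t\geq5$. Put $t=\mu s$ and $\omega=\omega_0+\eta\mu^{-1}\chi(t)$, with $\eta>0$ small. By \eqref{eq:K0},
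\[
\omega'+\xi\omega-\omega^2-\mathcal V=\frac{2NQ^2}{b^2}+\eta\Big[\chi'(t)+\frac{\ell_a-\omega_0}{\mu}\chi(t)\Big]-\frac{\eta^2\chi(t)^2}{\mu^2}.
\]
By Lemma \ref{lem:app}, for large $k$ the bracket is at least $\frac14$ when $t\leq\frac12$ or $t\geq5$. In between, it is bounded, and $Q^2b^{-2}\geq c$. So for some $\eta$ depending only on $m$, the right side is at least $c$ everywhere. By \eqref{eq:hardy},
\begin{equation}\label{eq:E3}
\cE[\varphi\Pi]\geq c\int(\varphi^2+|\nabla^H\varphi|^2).
\end{equation}
For large $k$, \eqref{eq:E1} and \eqref{eq:E3} absorb \eqref{eq:E2}, and $\cE[h]\geq c\int|h|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:steady}}

Let $m=2j$, and let $M$ be Appleton's soliton with $k$ even and large, normalized by \eqref{eq:norm}. The group $U(2j)/\Z_k$ acts effectively on $M$. Write $\C^{2j}=\C^j\oplus\C^j$, and fix a unit vector $e\in\C^j$. Define:
\begin{itemize}
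\item $T$, the image of the circle $\{\operatorname{diag}(\zeta I_j,\zeta^{-1}I_j):|\zeta|=1\}$;
\item $\cC$, the $T$-orbit of the point $o=[e:e]$ of the zero section $\CP^{2j-1}$;
\item $K$, the image of the group generated by the swap $(z_1,z_2)\mapsto(z_2,z_1)$ and two copies of the stabilizer $U(1)\times U(j-1)$ of $\C e$.
\end{itemize}
The group $K$ normalizes $T$ and preserves $\cC$. Only $\zeta=\pm1$ fix $o$, and these act trivially because $k$ is even. So $T$ acts freely on $\cC$.

The stabilizer of $o$ in $K$ fixes no nonzero vector of $T_oM$. Indeed, the scalars rotate the fiber, the swap acts as $-1$ on the tangent space of the line $\mathbb P(\C e\oplus\C e)$, and $U(j-1)\times U(j-1)$ has no fixed vector in the remaining directions. So (i) holds. Tensors which are $O(e^{-3f/4})$ lie in $L^2(e^f)$, so (ii) follows from Theorem \ref{thm:appleton} by a cutoff argument.

Apply Theorem \ref{thm:surgery} with $p$ a large prime. The link of $M/\Z_p$ is $\cS=\Sph^{4j-1}/\Gamma$, where
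\[
\Gamma=\{\omega\operatorname{diag}(\zeta I_j,\zeta^{-1}I_j):\omega^k=\zeta^p=1\}.
\]
As $\gcd(k,p)=1$, the group $\Gamma$ is cyclic and acts freely, so $\cS$ is a lens space. The centralizer of $\Gamma$ in $O(4j)$ is $U(j)\times U(j)$, so $\dim\I(\cS,\bar g_\infty)=2j^2$. The singular set of $M_p$ consists of the two coordinate subspaces $\CP^{j-1}$ of the zero section, which have codimension $2j+2$.

The new metric and potential are exponentially close to those of $M/\Z_p$, with all derivatives. By Gr\"onwall's inequality and $|\nabla^2f|=O(f^{-1})$, so are the flows of their gradients over the time intervals in Definition \ref{def:acyl}. Hence the new soliton is asymptotically $\cS$-cylindrical.

Finally, the scalar curvature of $M$ is a nonconstant analytic function of $s$. As in \S\ref{sec:expanding}, Killing fields of $M$ are therefore Killing fields of the level sets, and these form $\mathfrak u(2j)$ by \cite[Lemma 5.2]{law}. Those commuting with $T$ form $\mathfrak u(j)\oplus\mathfrak u(j)$. Among them, those tangent to $\cC$ preserve both lines $\C e$. Hence
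\[
\dim\I(M_p,g)=\dim G_\cC=\dim K=2+2(j-1)^2=2j^2-(n-4).
\]
This completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{amw} O.~Aharony, S.~Minwalla, and T.~Wiseman, \emph{Plasma-balls in large $N$ gauge theories and localized black holes}, arXiv:hep-th/0507219.

\bibitem{anderson} M.~T.~Anderson, \emph{A survey of Einstein metrics on 4-manifolds}, arXiv:0810.4830.

\bibitem{appleton} A.~Appleton, \emph{A family of non-collapsed steady Ricci solitons in even dimensions greater or equal to four}, arXiv:1708.00161.

\bibitem{beig-simon} R.~Beig and W.~Simon, \emph{On the uniqueness of static perfect-fluid solutions in general relativity}, Comm. Math. Phys. \textbf{144} (1992).

\bibitem{bhhsz} Y.~Bi, T.~Hao, S.~He, Y.~Shi, and J.~Zhu, \emph{A proof for the Riemannian positive mass theorem up to dimension 19}, arXiv:2603.02769.

\bibitem{brendle13} S.~Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. \textbf{194} (2013), 731--764.

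\bibitem{brendle14} S.~Brendle, \emph{Rotational symmetry of Ricci solitons in higher dimensions}, J. Differential Geom. \textbf{97} (2014), 191--214.

\bibitem{brendle-wang} S.~Brendle and Y.~Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{bryant} R.~L.~Bryant, \emph{Ricci flow solitons in dimension three with $SO(3)$-symmetries}, preprint (2005).

\bibitem{bunting} G.~L.~Bunting and A.~K.~M.~Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativity Gravitation \textbf{19} (1987).

\bibitem{bdgw} M.~Buzano, A.~S.~Dancer, M.~Gallaugher, and M.~Wang, \emph{Non-K\"ahler expanding Ricci solitons, Einstein metrics, and exotic cone structures}, Pacific J. Math. \textbf{273} (2015).

\bibitem{chan-lai} P.-Y.~Chan and Y.~Lai, \emph{Uniqueness of the Bryant soliton via the positive mass theorem}, arXiv:2611.31081.

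\bibitem{chodosh} O.~Chodosh, \emph{Expanding Ricci solitons asymptotic to cones}, Calc. Var. Partial Differential Equations \textbf{51} (2014), 1--15.

\bibitem{cds} R.~J.~Conlon, A.~Deruelle, and S.~Sun, \emph{Classification results for expanding and shrinking gradient K\"ahler--Ricci solitons}, Geom. Topol. \textbf{28} (2024), 267--351.

\bibitem{deng-wang} Y.~Deng and G.~Wang, \emph{Classification of cohomogeneity one steady gradient Ricci solitons in dimensions four and five}, arXiv:2611.08206.

\bibitem{deruelle} A.~Deruelle, \emph{Unique continuation at infinity for conical Ricci expanders}, Int. Math. Res. Not. (2017).

\bibitem{flw} P.~Figueras, J.~Lucietti, and T.~Wiseman, \emph{Ricci solitons, Ricci flow, and strongly coupled CFT in the Schwarzschild Unruh or Boulware vacua}, Classical Quantum Gravity \textbf{28} (2011).

\bibitem{ft} P.~Figueras and S.~Tunyasuvunakool, \emph{Localized plasma balls}, arXiv:1404.0018.

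\bibitem{hintz} P.~Hintz, \emph{Gluing small black holes along timelike geodesics I: formal solution}, arXiv:2306.07409.

\bibitem{israel} W.~Israel, \emph{Event horizons in static vacuum space-times}, Phys. Rev. \textbf{164} (1967).

\bibitem{kodama} H.~Kodama, \emph{Perturbative uniqueness of black holes near the static limit in all dimensions}, Progr. Theoret. Phys. \textbf{112} (2004).

\bibitem{law} M.~B.~Law, \emph{On steady and expanding Ricci solitons with asymptotic symmetries}, arXiv preprint (2025), revised version.

\bibitem{law-appleton} M.~B.~Law, \emph{Uniqueness and stability of Appleton's solitons}, arXiv:2611.10444.

\bibitem{sy79} R.~Schoen and S.-T.~Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45--76.

\bibitem{sy22} R.~Schoen and S.-T.~Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surv. Differ. Geom. \textbf{24}, International Press, 2022.

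\end{thebibliography}
\end{document}
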